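\documentclass[11pt]{amsart}
\usepackage{geometry}
\usepackage{amssymb}
\usepackage[T1]{fontenc}
\usepackage{hyperref}
\numberwithin{equation}{section}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem*{org}{Organization}

\newcommand{\C}{\mathbb C}
\newcommand{\cH}{\mathcal H}
\newcommand{\np}[1]{\langle (dd^c #1)^n\rangle}

\begin{document}

\title[Complex Monge-Amp\`ere equations and random points]{Complex Monge-Amp\`ere equations and random points:\\ A probabilistic approach}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $\Omega\Subset\C^n$ be a hyperconvex domain, $\phi$ a continuous maximal plurisubharmonic function (possibly unbounded) and $\mu$ a finite non-pluripolar measure. We give an explicit formula for the solution of $(dd^cu)^n=\mu$ with boundary values $\phi$: almost surely, it is the limit of the normalized logarithms of the Bergman kernels of the functions vanishing at independent random points drawn from $\mu$. We deduce a Blaschke type criterion of solvability for measures of infinite mass. On a projective manifold, we show that the hypersurface through random points converges to the solution of the Calabi-Yau equation, for every non-pluripolar measure. The same method proves Berman's conjecture that, on a K\"ahler-Einstein Fano manifold without holomorphic vector fields, the canonical point processes are well defined and converge to the K\"ahler-Einstein volume form.
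\end{abstract}

\maketitle

\tableofcontents

\section{Introduction}

Let $\Omega\Subset\C^n$ be a hyperconvex domain, $\phi$ a maximal plurisubharmonic (psh) function and $\mu$ a positive Radon measure on $\Omega$. We consider the generalized Dirichlet problem
\begin{equation}\label{eq:MA}
\left\lbrace
\begin{array}{l}
(dd^cu)^n=\mu \quad\textnormal{in }\Omega,\\
u\in\mathcal N_\phi(\Omega).
\end{array}\right.
\end{equation}
The second line means that $u$ has boundary values $\phi$ in the sense of Cegrell. We normalize $dd^c=\frac i\pi\partial\bar\partial$, so that $(dd^c\log|z|)^n=\delta_0$.

The existence theory began with Bedford and Taylor \cite{BT76} for continuous densities, and Ko\l odziej \cite{Kol98} extended it to densities in $L^p$, $p>1$. For $\phi=0$, Cegrell \cite{Ceg98,Ceg04} solved \eqref{eq:MA} for all finite measures that are \emph{non-pluripolar}, i.e.\ vanish on pluripolar sets. Other boundary values were treated in \cite{Ah07,Ceg08,ACCP09}. Recently Badiane, Lu, Sambou and Zeriahi \cite{BLSZ26} characterized the measures admitting a solution of finite energy, allowing $\phi$ to be unbounded from above. In these works the solution is obtained as an envelope, a minimizer, or a limit of other solutions.

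When $n=1$ one knows much more, since the Riesz formula writes the solution down. On the unit disc, with $\phi=0$ and $\mu$ a probability measure, it says that $u=\lim N^{-1}\log|B_N|$, where $B_N$ is a Blaschke product with $N$ zeros distributed according to $\mu$. The Riesz formula does not survive in higher dimension (see \cite[Section 4.3]{BLSZ26}). The description by zeros also seems to be lost, because any number of points may lie on one hyperplane.

Our first aim is to show that this description does survive when the zeros are chosen at random. Assume that $m:=\mu(\Omega)$ is finite and positive. Let $x_1,x_2,\dots$ be independent random points with law $\mu/m$, and set
\begin{equation}\label{eq:sample}
X_k:=\{x_1,\dots,x_{N_k}\},\qquad\text{where}\quad \lim_{k\to\infty}\frac{n!\,N_k}{k^n}=m .
\end{equation}
For a continuous function $\phi$ and a finite set $X$, put $\|f\|^2_{k\phi}:=\int_\Omega|f|^2e^{-2k\phi}dV$ and
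\[
K_{k\phi}(z\,|\,X):=\sup\{|f(z)|^2\;;\; f\in\mathcal O(\Omega),\ \|f\|_{k\phi}\le1,\ f=0\text{ on }X\}.
\]
We call a psh function $v$ a \emph{subsolution} if its non-pluripolar Monge-Amp\`ere measure satisfies $\np{v}\ge\mu$.

\begin{theorem}\label{thmA}
Let $\mu$ be a finite non-pluripolar measure and $\phi$ a continuous psh function on $\Omega$. Then there is a largest subsolution $u\le\phi$, and almost surely
\[
u_k:=\frac1{2k}\log K_{k\phi}(\cdot\,|\,X_k)\longrightarrow u\quad\text{in }L^1_{loc}(\Omega).
\]
If $\phi$ is maximal, then $u$ solves \eqref{eq:MA}.
\end{theorem}

Take for instance $\phi=0$ and $m=1$, and let $K$ be the ordinary Bergman kernel of $\Omega$. Since $K(z\,|\,X)$ is a quotient of Gram determinants and decreases with $X$, Cegrell's solution is almost surely
\[
u(x_0)=\lim_{N\to\infty}\frac1{2\,(n!\,N)^{1/n}}\log\frac{\det\big(K(x_i,x_j)\big)_{0\le i,j\le N}}{\det\big(K(x_i,x_j)\big)_{1\le i,j\le N}},
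\]
the limit being taken in $L^1_{loc}$ with respect to $x_0$. In Theorem \ref{thmA} the function $\phi$ may be unbounded. Unlike \cite{BLSZ26}, we do require it to be continuous inside $\Omega$.

Behind this formula lies a local statement, which for $n=1$ reduces to the Poincar\'e-Lelong formula. Note that \eqref{eq:sample} makes sense on any complex manifold.

\begin{theorem}\label{thmB}
Let $\mu$ be a finite non-pluripolar measure on a complex manifold $M$ of dimension $n$.
\begin{enumerate}
\item Almost surely, for every open set $U\subset M$ and all $f_k\in\mathcal O(U)$ vanishing on $X_k\cap U$, every psh cluster point of $k^{-1}\log|f_k|$ in $L^1_{loc}(U)$ is a subsolution on $U$.
\item Conversely, if $M=\Omega$ and $v$ is a subsolution, then almost surely there are $f_k\in\mathcal O(\Omega)$ vanishing on $X_k$ such that $k^{-1}\log|f_k|\to v$ in $L^1_{loc}(\Omega)$.
\end{enumerate}
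\end{theorem}

As a consequence we obtain a substitute for the Blaschke condition, in which no assumption is made on the mass or the energy. If $F$ is compact and $\mu(F)>0$, we denote by $X_k^F$ the random sets attached to ${\bf 1}_F\mu$.

\begin{corollary}\label{coroC}
Let $\mu\neq0$ be a non-pluripolar Radon measure on $\Omega$, $\phi$ a continuous maximal psh function and $B\Subset\Omega$ a ball. The following are equivalent:
\begin{enumerate}
\item there is a psh function $u\le\phi$ with $\np{u}=\mu$;
\item there is $C>0$ such that for every $F$, almost surely for all large $k$, some $f\in\mathcal O(\Omega)$ vanishing on $X_k^F$ satisfies $\|f\|_{k\phi}\le1$ and $\sup_B|f|e^{-k\phi}\ge e^{-Ck}$.
\end{enumerate}
One can take $\phi-u$ bounded if and only if {\rm(2)} holds for all balls, with $C$ independent of the ball.
\end{corollary}

In (1) the boundary values of $u$ are not prescribed. The function $u$ that we construct is the largest subsolution below $\phi$.

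We now turn to compact manifolds. Theorem \ref{thmB} has the following consequence.

\begin{theorem}\label{thmD}
Let $L$ be a big line bundle on a projective manifold $M$, and $\mu$ a non-pluripolar measure of mass ${\rm vol}(L)$. Take $N_k=h^0(M,kL)-1$ and let $D_k\in|kL|$ be a divisor passing through $X_k$. Then almost surely $k^{-1}[D_k]$ converges to the unique closed positive current $T\in c_1(L)$ with $\langle T^n\rangle=\mu$.
\end{theorem}

The closest earlier results are due to Berman, who introduced the probabilistic approach to Monge-Amp\`ere equations on projective manifolds. For a smooth volume form $\mu$, he obtained the solution of the Calabi-Yau equation as a limit of the \emph{expected} potentials of these divisors (see \cite{Ber17,Ber21}). Theorem \ref{thmD} gives almost sure convergence, and applies to all the measures covered by the existence theorem of \cite{BEGZ10}.

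Our last result concerns points that attract each other. Let $L$ be ample, with a metric of K\"ahler curvature $\omega$, and let $\nu$ be a smooth volume form of mass $1$. Put $d_k=h^0(M,kL)$, let $(s_i)$ be an orthonormal basis of $H^0(M,kL)$ in $L^2(\nu)$, and set
\[
\Delta_k(x_1,\dots,x_{d_k}):=\det(s_i(x_j)),\qquad Z_k(\gamma):=\int_{M^{d_k}}|\Delta_k|^{-2\gamma/k}\,d\nu^{\otimes d_k}.
\]
Let $E$ be the Monge-Amp\`ere energy. For smooth $\omega$-psh functions $\psi$ define
\[
\mathcal D_\gamma(\psi):=\log\int_Me^{-2\gamma(\psi-E(\psi))}d\nu,\qquad \Gamma(\gamma):=\sup_\psi\mathcal D_\gamma(\psi),
\]
and put $\delta(L):=\sup\{\gamma\,;\,\Gamma(\gamma)<\infty\}$. By Zhang \cite{Zha24}, $\delta(L)$ is the algebraic $\delta$-invariant of $L$. When $M$ is Fano and $L=-K_M$, we take for $\nu$ the normalized volume form given by the metric on $L$. The measure $|\Delta_k|^{-2/k}\nu^{\otimes d_k}$ is then canonical up to a constant factor. In this case $\delta(L)>1$ exactly when $M$ is K\"ahler-Einstein and has no nonzero holomorphic vector field \cite{BBJ21,Zha24}.

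\begin{theorem}\label{thmE}
If $0<\gamma<\delta(L)$, then $Z_k(\gamma)$ is finite for all large $k$ and
\begin{equation}\label{eq:free}
\lim_{k\to\infty}\frac1{d_k}\log Z_k(\gamma)=\Gamma(\gamma).
\end{equation}
If $M$ is a K\"ahler-Einstein Fano manifold without nonzero holomorphic vector fields and $L=-K_M$, then under the probability measures $Z_k(1)^{-1}|\Delta_k|^{-2/k}\nu^{\otimes d_k}$ the empirical measures $d_k^{-1}\sum_j\delta_{x_j}$ converge in probability to the normalized K\"ahler-Einstein volume form.
\end{theorem}

This proves conjectures of Berman \cite{Ber18}. He established the analogous convergence when $K_M$ is ample \cite{Ber17}. On the Fano side he treated log Fano curves, and higher dimensions under a zero-free hypothesis on $Z_k$ \cite{Ber21}. The lower bound in \eqref{eq:free} is also known from his work \cite{Ber24}. Our contribution is the upper bound, including the finiteness of $Z_k$. Fujita and Odaka \cite{FO18} showed that for $L=-K_M$ the integrability threshold of $Z_k$ is asymptotically at most $\delta(L)$. Hence this threshold tends to $\delta(L)$, and a Fano manifold is uniformly Gibbs stable if and only if $\delta(-K_M)>1$.

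All the proofs rest on one observation. A Gram determinant is a product of kernels $K(x_j\,|\,x_1,\dots,x_{j-1})$. A single function $f$ vanishing at the points bounds all these kernels from below, provided the norm is computed with a weight lying just above $k^{-1}\log|f|$. This weight depends on the points, and we get around the dependence by picking it from a countable family. The dimension counts that follow go back to Landau \cite{Lan67}; see \cite{Lin01,BN22} for their use in several variables.

\begin{org}
Section \ref{sect:prelim} collects the facts we need on Monge-Amp\`ere measures and Bergman kernels. In Section \ref{sect:interp} we prove an interpolation property of random points. Section \ref{sect:approach} uses it to identify the limit functions, and then treats the partition function $Z_k$. The main results are deduced in Section \ref{sect:proofs}.
\end{org}

\section{Preliminaries}\label{sect:prelim}

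We fix a continuous psh exhaustion $\rho<0$ of $\Omega$ and write $\beta=dd^c|z|^2$. A psh function is never identically $-\infty$ on a component.

\subsection{The complex Monge-Amp\`ere operator}

We use the following facts from \cite{BT82,BT87,GZbook}.
\begin{enumerate}
\item[(P1)] Let $v_k\to v$ in $L^1_{loc}$, all functions being psh. Then $\limsup v_k\le v$, with equality outside a pluripolar set. If $v\le\psi$ with $\psi$ continuous, then $v_k\le\psi+o(1)$ uniformly on compact sets (Hartogs' lemma).
\item[(P2)] If psh functions $w_j$ decrease to a locally bounded $w$, then $\int\theta(dd^cw_j)^n\to\int\theta(dd^cw)^n$ for every bounded quasi-continuous $\theta$ with compact support.
\item[(P3)] For any psh function $v$, the measures ${\bf 1}_{\{v>-t\}}(dd^c\max(v,-t))^n$ increase with $t$ to a measure $\np{v}$. This operator is superadditive and local in the plurifine topology.
\end{enumerate}

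Cegrell's class $\mathcal E$ is the domain of definition of $(dd^c\cdot)^n$, understood locally as in \cite{BLSZ26}. It is a convex cone, and it contains every psh majorant of its elements. On $\mathcal E$ the operator is continuous along decreasing sequences, and $\np{v}$ is the non-pluripolar part of $(dd^cv)^n$. The class $\mathcal N_0(\Omega)$ consists of the negative functions in $\mathcal E$ whose least maximal psh majorant is $0$. We write $u\in\mathcal N_\phi(\Omega)$ if $\phi+u_0\le u\le\phi$ for some $u_0\in\mathcal N_0(\Omega)$.

\begin{theorem}[\cite{Ceg04,Ah07,ACCP09}]\label{thm:Cegrell}
Let $\mu$ be a finite non-pluripolar measure.
\begin{enumerate}
\item There is $u_0\in\mathcal N_0(\Omega)$ with $(dd^cu_0)^n=\mu$.
\item Let $D$ be a smooth bounded strictly pseudoconvex domain, and let $\phi\in C(\overline D)$ be maximal psh in $D$. There is $u\in\mathcal N_\phi(D)$ with $(dd^cu)^n=\mu$ on $D$. Every $w\in\mathcal E(D)$ with $w\le\phi$ and $(dd^cw)^n\ge\mu$ satisfies $w\le u$.
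\end{enumerate}
\end{theorem}

\subsection{Weighted Bergman kernels}

Let $D\Subset\C^n$ be a domain and $\psi$ a continuous function on $D$. Let $\cH_{k\psi}$ be the Hilbert space of holomorphic functions on $D$ with $\|f\|_{k\psi}<\infty$. For a closed subspace $S$ with orthonormal basis $(e_i)$, put
\[
K_S(z):=\sum_i|e_i(z)|^2=\sup\{|f(z)|^2\;;\;f\in S,\ \|f\|_{k\psi}\le1\}.
\]
We write $K_{k\psi}$ when $S=\cH_{k\psi}$. Thus $K_{k\psi}=K_S+K_{S^\perp}$ and $\int_DK_Se^{-2k\psi}dV=\dim S$. The sub-mean value inequality gives
\begin{equation}\label{eq:submean}
K_{k\psi}\le e^{2k\psi+o(k)}\quad\text{uniformly on compact sets}.
\end{equation}
If $D$ is pseudoconvex and $\psi$ is psh, the Ohsawa-Takegoshi theorem gives $K_{k\psi}\ge c\,e^{2k\psi}$, with $c>0$ depending only on $D$ \cite{Dem92}.

The number $K_{k\psi}(z\,|\,X)$ is the squared distance from the evaluation functional at $z$ to the span of the evaluations at the points of $X$. Hence the reproducing kernel satisfies
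\begin{equation}\label{eq:chain}
\det\big(K_{k\psi}(y_i,y_j)\big)_{i,j\le r}=\prod_{j=1}^rK_{k\psi}(y_j\,|\,y_1,\dots,y_{j-1}).
\end{equation}

The next lemma is standard (see \cite{Lin01,Ber04}). We recall the proof, as our weights are only locally smooth.

\begin{lemma}\label{lem:density}
\begin{enumerate}
\item Let $w\in C^2(D)$ and $dd^cw\le\Theta$, where $\Theta$ is a continuous positive definite $(1,1)$-form. For every compact $F\subset D$,
\[
\limsup_k\frac{n!}{k^n}\int_FK_{kw}e^{-2kw}dV\le\int_F\Theta^n .
\]
\item Let $D$ be pseudoconvex and $w$ continuous and psh on $D$. If $w$ is smooth and strictly psh near $x$, then $\liminf_k\frac{n!}{k^n}K_{kw}e^{-2kw}dV\ge(dd^cw)^n$ at $x$.
\end{enumerate}
\end{lemma}

\begin{proof}
A positive definite Hermitian form $H$ satisfies
\[
\Big(\int_{\C^n}e^{-2kH}dV\Big)^{-1}dV=\frac{k^n}{n!}(dd^cH)^n .
\]

(1) For $x\in F$ choose $H$ with $dd^cH=\Theta(x)$. Uniformly in $x$, Taylor's formula gives $w(x+\zeta)\le{\rm Re}\,q(\zeta)+H(\zeta)+o(|\zeta|^2)$, where $q$ is a holomorphic polynomial with $q(0)=w(x)$. The sub-mean value inequality for $|fe^{-kq}|^2$ yields
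\[
\|f\|^2_{kw}\ge(1-o(1))\,|f(x)|^2e^{-2kw(x)}\int_{\{kH<R\}}e^{-2kH}dV .
\]
Let $k\to\infty$ and then $R\to\infty$.

(2) Assume $x=0$ and write $w={\rm Re}\,q+H+o(|z|^2)$. Let $\theta$ be a cut-off function equal to $1$ near $0$ and supported in a ball on which $w\ge{\rm Re}\,q+H/2$. H\"ormander's theorem provides $g$ with $\bar\partial g=e^{kq}\bar\partial\theta$ and $\int_D|g|^2|z|^{-2n}e^{-2kw}dV=O(e^{-ck})$ for some $c>0$. Then $g(0)=0$. The holomorphic function $f=\theta e^{kq}-g$ thus satisfies $|f(0)|=e^{kw(0)}$ and $\|f\|^2_{kw}\sim\int e^{-2kH}dV$.
\end{proof}

\begin{lemma}\label{lem:single}
Let $S\ne0$ be a closed subspace of $\cH_{k\psi}$. There is $f\in\mathcal O(D)$, vanishing at all common zeros of $S$, such that $\int_D\big|\log|f|-\frac12\log K_S\big|dV\le C$, where $C$ depends only on $D$.
\end{lemma}

\begin{proof}
Let $f=\sum a_ie_i$ with independent standard complex Gaussians $a_i$. The series almost surely converges locally uniformly. For almost every $z$, the variable $f(z)/K_S(z)^{1/2}$ is a standard Gaussian. The expectation of the integral is therefore ${\rm vol}(D)\,\mathbb E\big|\log|a_1|\big|$.
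\end{proof}

\subsection{The energy on a polarized manifold}\label{sect:energy}

Let $(M,L,\omega,\nu)$ be as in Theorem \ref{thmE}. For a smooth $\omega$-psh function $\psi$, set $\omega_\psi=\omega+dd^c\psi$ and
\[
E(\psi):=\frac1{(n+1)L^n}\sum_{j=0}^n\int_M\psi\,\omega_\psi^j\wedge\omega^{n-j}.
\]
This functional is non-decreasing, $E(\psi+c)=E(\psi)+c$, and its differential is $\omega_\psi^n/L^n$. We equip $H^0(M,kL)$ with the norm $\|s\|_{k\psi}^2=\int_M|s|^2e^{-2k\psi}d\nu$, define the kernels $K_{k\psi}$ as before, and put
\[
E_k(\psi):=-\frac1{2kd_k}\log\det\big(\langle s_i,s_j\rangle_{k\psi}\big).
\]
A change of basis and \eqref{eq:chain} give
\begin{equation}\label{eq:chain2}
|\Delta_k|^{-2\gamma/k}=e^{2\gamma d_kE_k(\psi)}\prod_{j=1}^{d_k}K_{k\psi}(x_j\,|\,x_1,\dots,x_{j-1})^{-\gamma/k}.
\end{equation}
We need the following known results.
\begin{enumerate}
\item[(E1)] $d_k^{-1}\sum_i|s_i|^2\,\nu\to\omega^n/L^n$ in $C^\infty$ \cite{MM07}, and $E_k(\psi)\to E(\psi)$ for each fixed $\psi$ \cite{BB10}.
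\item[(E2)] $E$ is convex along the curves $t\mapsto\frac1{2k}\log\sum_i e^{-2kt\lambda_i}|s_i|^2$, for real $\lambda_i$ \cite[Section 6]{BBGZ13}.
\item[(E3)] There are $\alpha,C>0$ with $\int e^{-2\alpha\psi}d\nu\le C$ whenever $\sup\psi=0$ \cite{GZbook}. For each $t>0$ there is $C_t$ such that $\log\int e^{-t\psi}d\nu\le C_t(1+|E(\psi)|)$ whenever $\sup\psi=0$ \cite{BB22}.
\item[(E4)] There are $l_0$ and $C$ with the following property. For every $l\ge1$, every $\omega$-psh function $v$ and every $x\in M$, some $\sigma\in H^0(M,(l+l_0)L)$ satisfies $|\sigma(x)|=e^{lv(x)}$ and $\int|\sigma|^2e^{-2lv}d\nu\le C$. This is the Ohsawa-Takegoshi theorem \cite{Dem12}.
\end{enumerate}

\section{Interpolation at random points}\label{sect:interp}

In this section $\mu$ is a finite non-pluripolar measure of mass $m$ on a complex manifold $M$, and $X_k$ is given by \eqref{eq:sample}. We abbreviate $N=N_k$.

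\subsection{Convergence in measure}

The argument of the next lemma is due to Cegrell \cite{Ceg98}; compare \cite[Section 4.2]{BLSZ26}.

\begin{lemma}\label{lem:measure}
If psh functions $v_k$ converge in $L^1_{loc}$ to a psh function $v$, then $v_k\to v$ in $\mu$-measure on compact sets.
\end{lemma}

\begin{proof}
Fix a compact set $F$ and $t>0$. Put $a_k=\max(v_k,-t)$ and $a=\max(v,-t)$. These functions are uniformly bounded on $F$. Let $b$ be a weak cluster point of $(a_k)$ in $L^2(F,\mu)$. By Mazur's lemma, some convex combinations of the tails of the sequence converge to $b$ $\mu$-a.e. They are psh and tend to $a$ in $L^1_{loc}$, so $b=a$ by (P1). Hence $\int_F(a_k-a)d\mu\to0$.

As $\limsup a_k\le a$, we also have $\int_F(a_k-a)^+d\mu\to0$. Thus $a_k\to a$ in $L^1(F,\mu)$. We conclude by letting $t\to\infty$, since $\mu(v=-\infty)=0$.
\end{proof}

\subsection{The interpolation property}

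\begin{definition}
A \emph{datum} $(D,\psi,F,\varepsilon)$ consists of a domain $D\subset M$, identified by a chart with a bounded domain of $\C^n$, a continuous function $\psi$ on $D$, a compact set $F\subset D$ and a number $\varepsilon>0$. We attach to it the random functions
\[
g_k:=\frac1{2k}\log K_{k\psi}(\cdot\,|\,X_k\cap D).
\]
\end{definition}

\begin{proposition}\label{prop:interp}
For each datum the following holds almost surely. Suppose that, along some subsequence, $g_k\ge v_k-o(1)$ uniformly on $F$, where the $v_k$ are psh on $D$ and converge in $L^1_{loc}$ to a psh function $v$. Then for every $\eta>0$ there are subspaces $V_k\subset\cH_{k\psi}$ such that
\begin{equation}\label{eq:interp}
\|f\|^2_{k\psi}\le e^{2k\eta}\sum_{x\in X_k\cap F}|f(x)|^2e^{-2k\psi(x)},\qquad f\in V_k,
\end{equation}
and, along that subsequence,
\begin{equation}\label{eq:dim}
\liminf\frac{n!}{k^n}\dim V_k\ge\mu\big(F\cap\{v>\psi-\varepsilon\}\big)-\frac{m\varepsilon}\eta .
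\end{equation}
\end{proposition}

\begin{proof}
{\bf Step 1.} For $j\le N$ put $g_{k,j}=\frac1{2k}\log K_{k\psi}(\cdot\,|\,\{x_1,\dots,x_{j-1}\}\cap D)$. This function depends only on $x_1,\dots,x_{j-1}$, and $g_{k,j}\ge g_k$. Call $j$ \emph{good} if $x_j\in F$ and $g_{k,j}(x_j)\ge\psi(x_j)-\varepsilon$. Given $x_1,\dots,x_{j-1}$, this has probability
\[
p_j=\frac1m\mu\big(F\cap\{g_{k,j}\ge\psi-\varepsilon\}\big)\ge\frac1m\mu\big(F\cap\{g_k\ge\psi-\varepsilon\}\big).
\]
Let $r$ be the number of good indices. By the Azuma-Hoeffding inequality, the event $r<\sum_jp_j-N^{2/3}$ has probability at most $\exp(-N^{1/3}/2)$. This is summable in $k$, so almost surely $r\ge\sum_jp_j-N^{2/3}$ for all large $k$.

From now on we fix an outcome with this property. Along a subsequence as in the statement, Lemma \ref{lem:measure} gives
\[
\liminf\frac{n!}{k^n}\,r\ge\mu\big(F\cap\{v>\psi-\varepsilon\}\big).
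\]

{\bf Step 2.} Let $y_1,\dots,y_r$ be the points with good indices, in their original order. Define $T:\cH_{k\psi}\to\C^r$ by $Tf=(f(y_i)e^{-k\psi(y_i)})_i$, and put $A=TT^*$. Dropping vanishing conditions increases the kernels, so \eqref{eq:chain} gives $\det A\ge e^{-2k\varepsilon r}$. By \eqref{eq:submean}, every eigenvalue of $A$ is at most ${\rm tr}\,A\le e^{o(k)}$. If $s$ eigenvalues are smaller than $e^{-2k\eta}$, then
\[
e^{-2k\varepsilon r}\le e^{-2k\eta s}e^{o(k)r},\qquad\text{hence}\quad s\le(\varepsilon+o(1))N/\eta .
\]
Let $V_k$ be the image under $T^*$ of the sum of the other eigenspaces. Its dimension is $r-s$, which proves \eqref{eq:dim}. For $f=T^*c\in V_k$, with $c$ in that sum, we have
\[
\|f\|_{k\psi}^2=\langle Ac,c\rangle\le e^{2k\eta}|Ac|^2=e^{2k\eta}|Tf|^2 .
\]
This gives \eqref{eq:interp}.
\end{proof}

\section{The probabilistic approach}\label{sect:approach}

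\subsection{Limits are subsolutions}

\begin{proposition}\label{prop:sub}
Assertion {\rm(1)} of Theorem \ref{thmB} holds.
\end{proposition}

\begin{proof}
Fix a countable atlas. Consider the data in which $D$ is a rational ball relatively compact in a chart, $\psi$ is a real polynomial with rational coefficients, $F$ is a finite union of closed rational balls, and $\varepsilon$ is rational. There are countably many of them, so almost surely Proposition \ref{prop:interp} holds for all. Let $v_k=k^{-1}\log|f_k|$ converge to $v$ along a subsequence, and fix such a ball $D\Subset U$.

{\bf Step 1.} Assume that $\psi$ is psh on $D$ and $\psi\ge v$ on $\overline D$. By (P1) we have $\|f_k\|_{k\psi}\le e^{o(k)}$, where the norm is taken on $D$. Since $f_k$ vanishes on $X_k\cap D$, it follows that $g_k\ge v_k-o(1)$. Let $V_k$ be given by Proposition \ref{prop:interp}.

Take $\chi\in C_c^\infty(D)$ with $0\le\chi\le1$ and $\chi=1$ on $F$, and let $F'$ be its support. Set $w=\psi-2\eta\chi$. For $f\in V_k$, we apply \eqref{eq:interp} and then \eqref{eq:submean} for the weight $w$:
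\[
\int_{D\setminus F'}|f|^2e^{-2kw}dV\le\|f\|^2_{k\psi}\le e^{2k\eta}\,N\,e^{-4k\eta+o(k)}\|f\|^2_{kw}=o(1)\|f\|^2_{kw}.
\]
Summing over a basis of $V_k$ that is orthonormal for $\|\cdot\|_{kw}$, we get
\[
(1-o(1))\dim V_k\le\int_{F'}K_{kw}e^{-2kw}dV .
\]
We have $dd^cw\le dd^c\psi+C\eta\beta$, where $C>0$ depends only on $\chi$. So Lemma \ref{lem:density} and \eqref{eq:dim} yield
\begin{equation}\label{eq:step1}
\mu\big(F\cap\{v>\psi-\varepsilon\}\big)-\frac{m\varepsilon}\eta\le\int_{F'}(dd^c\psi+C\eta\beta)^n .
\end{equation}

{\bf Step 2.} Fix $t>0$ and put $v^t=\max(v,-t)$. There are rational polynomials $\psi_i$, psh on $D$, that decrease to $v^t$ on $\overline D$. Indeed, it suffices to add $2^{-i}(1+|z|^2)$ to decreasing smooth regularizations of $v^t$, and to approximate the results closely enough in $C^2(\overline D)$.

Apply \eqref{eq:step1} to $\psi_i$ and let $i\to\infty$, using (P2) and the compactness of $F'$. Then let $\varepsilon\to0$, and finally $\eta\to0$. We obtain
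\[
\mu(F\cap\{v>-t\})\le\int_{F'}(dd^cv^t)^n .
\]
Given a compact set and an open neighbourhood of it in $D$, we can place $F\subset F'$ between them. Hence ${\bf 1}_{\{v>-t\}}\mu\le(dd^cv^t)^n$ on $D$. Restricting to $\{v>-t\}$ and letting $t\to\infty$ gives $\mu\le\np{v}$.
\end{proof}

\subsection{Limits dominate subsolutions}

Here $M=\Omega$, and $\phi$ and $u_k$ are as in Theorem \ref{thmA}.

\begin{proposition}\label{prop:super}
Almost surely, every psh cluster point $v$ of $(u_k)$ satisfies $v\ge w$ for all subsolutions $w\le\phi$.
\end{proposition}

\begin{proof}
Fix a countable family $\mathcal C$ of non-negative functions in $C_c(\Omega)$ such that every lower semicontinuous function $\Omega\to[0,\infty]$ is the limit of an increasing sequence in $\mathcal C$. Finite maxima of rational multiples of bump functions on rational balls will do. Fix also a sequence of compact sets whose interiors exhaust $\Omega$.

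Almost surely, Proposition \ref{prop:interp} holds for all data $(\Omega,\phi-\chi,F,\varepsilon)$ with $\chi\in\mathcal C$, $F$ in this sequence and $\varepsilon$ rational. By the law of large numbers we may also assume that $\frac{n!}{k^n}\sum_{j\le N_k}\delta_{x_j}\to\mu$ weakly. We work along a subsequence on which $u_k\to v$. Note that $v\le\phi$ by \eqref{eq:submean}.

{\bf Step 1.} Let $W\le\phi$ be continuous and psh on $\Omega$, and smooth and strictly psh near $F$. We claim that
\begin{equation}\label{eq:claim}
\int_{F\cap\{v<W\}}(dd^cW)^n\le\mu(F\cap\{v\le W\})+\mu(\Omega\setminus F).
\end{equation}
Choose $\psi=\phi-\chi\ge v$ with $\chi\in\mathcal C$. By (P1), $u_k\le\psi+o(1)$ on compact sets. Suppose that $f$ vanishes on $X_k$ and $\|f\|_{k\phi}\le1$. Then $|f|\le e^{k\psi+o(k)}$ on the support of $\chi$, so $\|f\|_{k\psi}\le e^{o(k)}$. Hence $g_k\ge u_k-o(1)$, and Proposition \ref{prop:interp} provides spaces $V_k$.

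Let $S_k$ be the space of all $f\in\cH_{kW}$ such that
\begin{itemize}
\item $f$ agrees on $X_k$ with some $g\in V_k$;
\item $f=0$ on $X_k\cap F\cap\{\psi\le W+2\eta\}$.
\end{itemize}
By \eqref{eq:interp}, restriction to $X_k$ is injective on $V_k$. The first requirement therefore amounts to at most $N-\dim V_k$ linear conditions. Thus
\begin{equation}\label{eq:codim}
\limsup\frac{n!}{k^n}\,{\rm codim}\,S_k\le m-\mu(F\cap\{v>\psi-\varepsilon\})+\frac{m\varepsilon}\eta+\mu(F\cap\{\psi\le W+2\eta\}).
\end{equation}

Take $f\in S_k$ with $\|f\|_{kW}=1$, and let $g\in V_k$ agree with $f$ on $X_k$. By the second requirement and \eqref{eq:submean}, we have $|f|e^{-k\psi}\le e^{-2k\eta+o(k)}$ on $X_k\cap F$. Then \eqref{eq:interp} gives $\|g\|_{k\psi}\le1$ for large $k$. Since $W\le\phi$ and $\psi\le\phi$, we get $\|f-g\|_{k\phi}\le2$. As $f-g$ vanishes on $X_k$, it follows that
\[
|f|\le2e^{ku_k}+|g|\le e^{k\psi+o(k)}\quad\text{on }F.
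\]
Consequently $K_{S_k}e^{-2kW}\to0$ on $F\cap\{\psi<W\}$.

Now $K_{kW}=K_{S_k}+K_{S_k^\perp}$, and $K_{S_k^\perp}e^{-2kW}$ has integral ${\rm codim}\,S_k$. By Lemma \ref{lem:density}(2) and Fatou's lemma, $\int_{F\cap\{\psi<W\}}(dd^cW)^n$ is bounded by the right-hand side of \eqref{eq:codim}. Let $\psi$ decrease to $v$, so that $\mu(F\cap\{v>\psi-\varepsilon\})\to\mu(F)$. Then let $\varepsilon\to0$, and finally $\eta\to0$. This proves \eqref{eq:claim}.

{\bf Step 2.} Let $a$ be psh with $\phi-C\le a\le\phi-\tau$ and $dd^ca\ge\tau\beta$, for some $C,\tau>0$. We show that
\begin{equation}\label{eq:claim2}
\int_{\{v<a\}}(dd^ca)^n\le\mu(v<a).
\end{equation}
Given $F$, choose $A$ so large that $A\rho<-C$ on $F$. Let $a_i\searrow a$ be the standard regularizations of $a$. For large $i$ they are defined near the compact set $P=\{A\rho\le-\tau/4\}$, and $a_i<\phi-\tau/2$ on $P$. Put
\[
W_i=\max(a_i,\phi+A\rho)\ \text{ on }P,\qquad W_i=\phi+A\rho\ \text{ on }\Omega\setminus P .
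\]
Then $W_i\le\phi$ is continuous and psh, and $W_i=a_i$ near $F$. Since $a\le a_i$, Step 1 gives
\[
\int_{F\cap\{v<a\}}(dd^ca_i)^n\le\mu(F\cap\{v\le a_i\})+\mu(\Omega\setminus F).
\]
Let $i\to\infty$ and apply (P2) to $\theta=\theta_0\min(1,j(a-v)^+)$, where $0\le\theta_0\le1$ is continuous and supported in $F$. Letting $j\to\infty$ and exhausting $\Omega$, we obtain $\int_{\{v<a\}}(dd^ca)^n\le\mu(v\le a)$. Applying this to $a-c$ and letting $c\searrow0$ gives \eqref{eq:claim2}.

{\bf Step 3.} Let $w\le\phi$ be a subsolution. Assume $|z|<R$ on $\Omega$, and put
\[
q=\tau(|z|^2-R^2-1),\qquad a=\max(w,\phi-t)+q .
\]
By (P3), $(dd^ca)^n\ge{\bf 1}_{\{w>\phi-t\}}\mu+\tau^n\beta^n$. Since $\mu$ is finite, \eqref{eq:claim2} yields
\[
\tau^n\int_{\{v<w+q\}}\beta^n\le\tau^n\int_{\{v<a\}}\beta^n\le\mu(w\le\phi-t).
\]
The right-hand side tends to $0$ as $t\to\infty$. So $v\ge w+q$ almost everywhere, hence everywhere. We finish by letting $\tau\to0$.
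\end{proof}

\subsection{The partition function}

We return to the setting of Section \ref{sect:energy}. For attracting points we need a countable family of weights together with a bound on its size. We build it from Demailly's approximation \cite{Dem92}. The convexity argument used for (2) below is that of \cite[Section 7]{BBGZ13}.

\begin{lemma}\label{lem:net}
For each large integer $l$ there are a countable set $\mathcal S_l$ of smooth $\omega$-psh functions with supremum $0$, and constants $C_l$ and $\tau_l=O(l^{-1}\log l)$, with the following properties, where $p=l+l_0$.
\begin{enumerate}
\item $\#\{\psi\in\mathcal S_l\,;\,|E(\psi)|\le R\}\le e^{C_l(1+R)}$ for all $R\ge0$.
\item $E_k(\psi)\le E(\psi)+\varepsilon_{k,l}(1+|E(\psi)|)$ for all $\psi\in\mathcal S_l$, where $\varepsilon_{k,l}\to0$ as $k\to\infty$.
\item If $v$ is $\omega$-psh, $\sup v=0$ and $e^{-2lv}$ is integrable, then some $\psi\in\mathcal S_l$ satisfies
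\[
v\le\psi+\tau_l\qquad\text{and}\qquad\int_Me^{2p\psi-2lv}d\nu\le e^{2l\tau_l}.
\]
\end{enumerate}
\end{lemma}

\begin{proof}
We write $\|\cdot\|$ for the sup norm, and $C_l$ may change from line to line. Let $\mathcal Q$ be the finite dimensional real vector space spanned by the functions $|\sigma|^2$, $\sigma\in H^0(M,pL)$. Let $\mathcal B$ be the set of functions $\psi=\frac1{2p}\log Q$, where $Q=\sum_i|\sigma_i|^2>0$ and $\|Q\|=1$. We take for $\mathcal S_l$ a maximal subset of $\mathcal B$ whose elements are at mutual distance at least $1/l$.

All norms on $\mathcal Q$ are equivalent, so $|\nabla Q|\le C_l$. Put $r=\min Q=e^{-2p\|\psi\|}$. Then $Q\le C_lr$ on some ball of radius $r$, whence $\int Q^{-2n-1}d\nu\ge(C_lr)^{-1}$. Together with (E3), this shows that on $\mathcal B$
\begin{equation}\label{eq:osc}
|\nabla\psi|\le C_le^{2p\|\psi\|}\qquad\text{and}\qquad\|\psi\|\le C_l(1+|E(\psi)|).
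\end{equation}

(1) Two distinct elements of $\mathcal S_l$ of norm at most $R$ correspond to points $Q,Q'$ of the unit ball of $\mathcal Q$ with $\|Q-Q'\|\ge e^{-2pR}$. By a volume count there are at most $e^{C_l(1+R)}$ such elements. Now use \eqref{eq:osc}.

(2) We may assume that the orthonormal basis $(s_i)$ is also orthogonal for $\|\cdot\|_{k\psi}$. Write $\|s_i\|_{k\psi}=e^{k\lambda_i}$. Then $0\le\lambda_i\le\|\psi\|$ and $E_k(\psi)=-d_k^{-1}\sum\lambda_i$. Put
\[
\varphi_t=\frac1{2k}\log\Big(\frac1{d_k}\sum_ie^{-2kt\lambda_i}|s_i|^2\Big).
\]
We have $|\dot\varphi_0|\le\|\psi\|$, and the integral of $\dot\varphi_0$ against $d_k^{-1}\sum|s_i|^2\nu$ equals $E_k(\psi)$. By (E1), $\varphi_0\to0$ in $C^2$, and this measure differs from $\omega_{\varphi_0}^n/L^n$ by $o(1)$ in total variation. So (E2) gives
\[
E(\varphi_1)\ge E(\varphi_0)+\frac1{L^n}\int_M\dot\varphi_0\,\omega_{\varphi_0}^n\ge E_k(\psi)-o(1)(1+\|\psi\|),
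\]
where $o(1)$ does not depend on $\psi$.

By \eqref{eq:osc}, both $k\psi$ and the local weights of $kL$ vary by $O(1)$ on balls of radius $(kC_l)^{-1}e^{-2p\|\psi\|}$. The sub-mean value inequality on these balls yields
\[
\varphi_1\le\frac1{2k}\log K_{k\psi}\le\psi+\frac{C_l}k(\log k+\|\psi\|).
\]
Since $E$ is non-decreasing, (2) follows from these two estimates and \eqref{eq:osc}.

(3) Let $(\sigma_i)$ be an orthonormal basis of $H^0(M,pL)$ for the norm $(\int|\sigma|^2e^{-2lv}d\nu)^{1/2}$. Put $Q=\sum|\sigma_i|^2$, which is positive for large $l$, and $b=\frac1{2p}\log Q$. By (E4), $Q\ge C^{-1}e^{2lv}$. As $v\le0$, this gives $b\ge v-C/p$, and (E1) gives $Q\le Cp^n$. In particular $|\sup b|\le Cp^{-1}\log p$. Moreover
\[
\int_Me^{2pb-2lv}d\nu=d_p\le Cp^n .
\]
The function $b-\sup b$ lies in $\mathcal B$, and any $\psi\in\mathcal S_l$ within distance $1/l$ of it has the required properties.
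\end{proof}

\begin{proposition}\label{prop:upper}
If $0<\gamma<\delta(L)$, then $\limsup_kd_k^{-1}\log Z_k(\gamma)\le\Gamma(\gamma)$.
\end{proposition}

\begin{proof}
Write $N=d_k$. Fix a large $l$, and put $p=l+l_0$ and $\gamma_l=\gamma p/(l-\gamma)$, so that $\gamma_l\searrow\gamma$ as $l\to\infty$. For $\psi\in\mathcal S_l$ set
\[
\Lambda_\psi:=e^{4\gamma\tau_l}\int_Me^{-2\gamma_l\psi}d\nu .
\]
Let $A_\psi$ be the set of $(x_1,\dots,x_N)\in M^N$ such that
\begin{equation}\label{eq:predictable}
\int_MK_{k\psi}(y\,|\,x_1,\dots,x_{j-1})^{-\gamma/k}d\nu(y)\le\Lambda_\psi\qquad\text{for }j=1,\dots,N.
\end{equation}

{\bf Step 1.} The $j$-th condition in \eqref{eq:predictable} involves only $x_1,\dots,x_{j-1}$. We can thus integrate \eqref{eq:chain2} successively in $x_N,x_{N-1},\dots,x_1$, and find
\begin{equation}\label{eq:cell}
\int_{A_\psi}|\Delta_k|^{-2\gamma/k}d\nu^{\otimes N}\le\big(e^{2\gamma E_k(\psi)}\Lambda_\psi\big)^N .
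\end{equation}

{\bf Step 2.} We show that the sets $A_\psi$ cover almost all of $M^N$ when $k>l$ and $kL$ is very ample. Consider the $(N-1)$-tuples of points that impose independent conditions on $|kL|$ and determine a smooth divisor. They form a Zariski open set. It is not empty: a smooth divisor exists by Bertini's theorem, and evaluation at its points has a one dimensional kernel, so suitable $N-1$ of them determine it.

Assume that $(x_1,\dots,x_{N-1})$ lies in this set. Let $s$ vanish at these points, with $\sup|s|=1$, and put $v=k^{-1}\log|s|$. The divisor of $s$ is smooth and $l<k$, so $e^{-2lv}$ is integrable. Take $\psi$ as in Lemma \ref{lem:net}(3). Then $\|s\|_{k\psi}\le e^{k\tau_l}$. Since $s$ vanishes at $x_1,\dots,x_{j-1}$ for every $j\le N$, we get
\[
K_{k\psi}(\cdot\,|\,x_1,\dots,x_{j-1})\ge e^{2k(v-\tau_l)},\qquad j=1,\dots,N.
\]
H\"older's inequality and $\psi\le0$ give
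\[
\int_Me^{-2\gamma v}d\nu\le\Big(\int_Me^{2p\psi-2lv}d\nu\Big)^{\gamma/l}\Big(\int_Me^{-2\gamma_l\psi}d\nu\Big)^{1-\gamma/l}\le e^{2\gamma\tau_l}\int_Me^{-2\gamma_l\psi}d\nu .
\]
Hence \eqref{eq:predictable} holds.

{\bf Step 3.} It remains to sum \eqref{eq:cell} over $\mathcal S_l$. The functions $t\mapsto\mathcal D_t(\psi)$ are convex. So $\Gamma\ge0$ is convex, hence continuous on $(0,\delta(L))$. Fix $\gamma'\in(\gamma,\delta(L))$ and take $\alpha<\gamma$ as in (E3). If $\sup\psi=0$, then $\mathcal D_\alpha(\psi)\le C-2\alpha|E(\psi)|$ and $\mathcal D_{\gamma'}(\psi)\le\Gamma(\gamma')$. By convexity there are $c,C_0>0$ such that, for all large $l$,
\begin{equation}\label{eq:coercive}
\mathcal D_{\gamma_l}(\psi)\le C_0-c|E(\psi)|.
\end{equation}
Fix $\theta\in(0,1)$. Averaging \eqref{eq:coercive} with the bound $\mathcal D_{\gamma_l}\le\Gamma(\gamma_l)$ gives
\[
\mathcal D_{\gamma_l}(\psi)\le\Gamma(\gamma_l)+\theta C_0-\theta c|E(\psi)| .
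\]
By Lemma \ref{lem:net}(2), we also have
\[
2\gamma E_k(\psi)+\log\Lambda_\psi\le\mathcal D_{\gamma_l}(\psi)+4\gamma\tau_l+2(\gamma_l-\gamma)|E(\psi)|+2\gamma\varepsilon_{k,l}(1+|E(\psi)|).
\]
Choose $l$ so large that $\Gamma(\gamma_l)+4\gamma\tau_l\le\Gamma(\gamma)+\theta$ and $2(\gamma_l-\gamma)\le\theta c/4$. For large $k$ we have $2\gamma\varepsilon_{k,l}\le\min(\theta,\theta c/4)$. Steps 1 and 2 then give
\[
Z_k(\gamma)\le e^{N(\Gamma(\gamma)+(C_0+2)\theta)}\sum_{\psi\in\mathcal S_l}e^{-N\theta c|E(\psi)|/2}.
\]
By Lemma \ref{lem:net}(1), the last sum is bounded independently of $k$ as soon as $N\theta c/2\ge C_l+1$. Let $k\to\infty$ and then $\theta\to0$.
\end{proof}

\section{Proofs of the main results}\label{sect:proofs}

\subsection{Proof of Theorem \ref{thmA}}

By \eqref{eq:submean}, $u_k\le\phi+o(1)$ on compact sets. Counting dimensions, we find a nonzero polynomial $P_k$ of degree at most $Ck$ vanishing on $X_k$. Normalize it so that $\sup|P_k|=1$ on a fixed ball containing $\Omega$. By the Bernstein-Walsh inequality, $k^{-1}\log|P_k|$ is bounded in $L^1_{loc}(\C^n)$. Multiplying by $P_k$ and using the Ohsawa-Takegoshi theorem, we get
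\[
u_k\ge k^{-1}\log|P_k|+\phi-C/k .
\]
Hence $(u_k)$ is relatively compact in $L^1_{loc}(\Omega)$, and its cluster points are psh functions $v\le\phi$.

By Lemma \ref{lem:single}, there are $f_k$ vanishing on $X_k$ with $k^{-1}\log|f_k|-u_k\to0$ in $L^1$. Almost surely, then, every cluster point $v$ is a subsolution by Proposition \ref{prop:sub}. By Proposition \ref{prop:super}, it dominates every subsolution lying below $\phi$. So the largest subsolution $u\le\phi$ exists, and it is the only cluster point.

Assume now that $\phi$ is maximal, and let $u_0$ be as in Theorem \ref{thm:Cegrell}(1). Since $\phi+u_0$ is a subsolution, $\phi+u_0\le u\le\phi$. Thus $u\in\mathcal N_\phi(\Omega)$. Exhaust $\Omega$ by smooth strictly pseudoconvex domains $\Omega_j$, and let $w_j$ be the solution on $\Omega_j$ given by Theorem \ref{thm:Cegrell}(2). The same theorem gives $\phi\ge w_j\ge w_{j+1}\ge u$ on $\Omega_j$. Hence $w=\lim w_j$ lies in $\mathcal E$, with $u\le w\le\phi$ and $(dd^cw)^n=\mu$. As $w$ is a subsolution, $w=u$. \qed

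\subsection{Proof of Theorem \ref{thmB}}

Assertion (1) is Proposition \ref{prop:sub}. For (2), choose continuous psh functions $\phi_i$ on $\Omega$ decreasing to $v$ \cite{FN80}. The largest subsolution $w_i\le\phi_i$ satisfies $v\le w_i\le\phi_i$, so $w_i\to v$ in $L^1_{loc}$. By Theorem \ref{thmA} and Lemma \ref{lem:single}, almost surely there are, for each $i$, functions $f_{i,k}$ vanishing on $X_k$ with $k^{-1}\log|f_{i,k}|\to w_i$. We take $f_k=f_{i(k),k}$, where $i(k)\to\infty$ slowly enough. \qed

\medskip

We next prove Corollary \ref{coroC}.

\begin{proof}
Let $u_k^F$ and $u^F$ be the functions of Theorem \ref{thmA} for the measure ${\bf 1}_F\mu$. Up to an arbitrarily small change of $C$, condition (2) says that $\liminf_k\sup_B(u^F_k-\phi)\ge-C$ almost surely.

If $u$ is as in (1), then $u^F\ge u$. The lower limit is then at least the essential supremum of $u-\phi$ on $B$. This gives (2), and $C$ does not depend on $B$ if $\phi-u$ is bounded.

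Conversely, (2) and (P1) give $\sup_{\overline B}(u^F-\phi)\ge-C$. Let $F_j$ be compact sets whose interiors exhaust $\Omega$. The functions $u^{F_j}$ decrease to a psh function $u$ with $\sup_{\overline B}(u-\phi)\ge-C$. If this holds for every ball, then $u\ge\phi-C$ by upper semicontinuity.

For $t>0$, the function $\theta=\min(1,(u+t)^+)$ vanishes outside $\{u^{F_j}>-t\}$. Hence
\[
\theta\,(dd^c\max(u^{F_j},-t))^n=\theta\,{\bf 1}_{F_j}\mu .
\]
By (P2), $\theta\,(dd^c\max(u,-t))^n=\theta\mu$. As $t$ is arbitrary and $\mu$ is non-pluripolar, $\np{u}=\mu$.
\end{proof}

\subsection{Proof of Theorem \ref{thmD}}

Since $n!\,h^0(M,kL)/k^n\to{\rm vol}(L)$, the numbers $N_k$ satisfy \eqref{eq:sample}. Fix a smooth metric on $L$ with curvature form $\Theta$. Let $s_k$ define $D_k$, with $\sup|s_k|=1$. The $\Theta$-psh functions $k^{-1}\log|s_k|$ form a relatively compact family in $L^1$. Hence the currents $k^{-1}[D_k]$ have cluster points, all of the form $T=\Theta+dd^c\varphi$ with $\varphi$ a cluster point of this family.

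Applying Theorem \ref{thmB}(1) in local trivializations of $L$, we see that almost surely every such $T$ satisfies $\langle T^n\rangle\ge\mu$. By \cite{BEGZ10}, the mass of $\langle T^n\rangle$ is at most ${\rm vol}(L)=\mu(M)$. Therefore $\langle T^n\rangle=\mu$. By \cite[Theorem A]{BEGZ10}, this equation has only one solution in $c_1(L)$. \qed

\subsection{Proof of Theorem \ref{thmE}}

Write $N=d_k$. The upper bound in \eqref{eq:free} is Proposition \ref{prop:upper}. For the lower bound, fix a smooth $\omega$-psh function $\psi$. Each kernel in \eqref{eq:chain2} is at most $e^{2k\psi(x_j)+o(k)}$, so by (E1)
\[
\liminf_k\frac1N\log Z_k(\gamma)\ge2\gamma E(\psi)+\log\int_Me^{-2\gamma\psi}d\nu=\mathcal D_\gamma(\psi).
\]
Taking the supremum over $\psi$ proves \eqref{eq:free}.

Now let $M$ be as in the second assertion, so that $\delta(L)>1$, and let $\nu_{KE}$ be the normalized K\"ahler-Einstein volume form. Fix $h\in C^\infty(M)$ and $t\in(0,1)$. Replace $\nu$ by the normalization of $e^{th}\nu$. This does not affect $\delta(L)$, and it multiplies $\Delta_k$ by a constant of modulus $e^{O(N)}$. So \eqref{eq:free} gives, for the expectation under the canonical process,
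\begin{equation}\label{eq:laplace}
\lim_k\frac1N\log\mathbb E\,e^{t\sum_jh(x_j)}=\Phi(t)-\Phi(0),\qquad\Phi(t):=\sup_\psi\log\int_Me^{th-2(\psi-E(\psi))}d\nu .
\end{equation}

Choose $\psi_t$ with $\sup\psi_t=0$ attaining the supremum $\Phi(t)$ up to $t^2$. Let $\nu_t$ be the normalization of $e^{-2\psi_t}\nu$. Then
\[
\Phi(t)\le\mathcal D_1(\psi_t)+\log\int_Me^{th}d\nu_t+t^2\le\Phi(0)+t\int_Mh\,d\nu_t+O(t^2).
\]
Moreover $\mathcal D_1(\psi_t)\to\Gamma(1)$ as $t\to0$. The argument that gave \eqref{eq:coercive} then shows that $E(\psi_t)$ stays bounded.

We use the following facts from \cite[Section 6]{BBGZ13}. Normalized potentials of bounded energy form a compact set in $L^1$. On this set $E$ is upper semicontinuous and $\psi\mapsto e^{-2\psi}\in L^1(\nu)$ is continuous. The maximizers of $\mathcal D_1$ among potentials of finite energy are the K\"ahler-Einstein potentials, and the maximum is $\Gamma(1)$. Since the K\"ahler-Einstein metric is unique \cite{BM87}, it follows that $\nu_t\to\nu_{KE}$. Hence
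\[
\Phi(t)-\Phi(0)\le t\int_Mh\,d\nu_{KE}+o(t).
\]
Given $\varepsilon>0$, fix $t$ so small that the error term is at most $t\varepsilon/2$. By \eqref{eq:laplace} and Markov's inequality,
\[
\mathbb P\Big(\frac1N\sum_jh(x_j)\ge\int_Mh\,d\nu_{KE}+\varepsilon\Big)\le e^{-Nt\varepsilon/2+o(N)}.
\]
Applying this to $h$ and $-h$ completes the proof. \qed

\end{document}
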